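\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mb}{\mathrm{mb}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\avg}{\operatorname{avg}}

\title{On the linear structure of C*-algebras with the Lifting Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We prove that every separable non-nuclear C*-algebra with Kirchberg's Lifting Property (LP) is completely isomorphic to $C^*(F_2)$. The isomorphism can be chosen to respect maximal tensor norms, and in this form the statement characterizes the LP among separable non-nuclear C*-algebras.

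The main tool is a factorization theorem. If a unital completely positive map on a certain free group C*-algebra almost fixes the finitely many generators, then the identity map of $C^*(F_2)$ factors through it. The proof uses property (T) to correct errors.

We also construct a separable non-nuclear C*-algebra with the LP which does not have $C^*(F_2)$ as a subalgebra, or even as a subquotient.
\end{abstract}

\maketitle

\section{Introduction}

Milutin's theorem \cite{Milutin} says that the Banach spaces $C(X)$, for $X$ uncountable, compact and metrizable, are all isomorphic. Kirchberg \cite{KirchbergCAR} found a noncommutative counterpart: every separable nuclear C*-algebra which is not of type I is completely isomorphic to the CAR algebra.

By the Choi--Effros Theorem \cite{ChoiEffros}, separable nuclear C*-algebras have the Lifting Property (LP) of \cite{Kirchberg}: completely positive maps from them into quotient C*-algebras lift. The basic non-nuclear example is the full C*-algebra of a free group \cite{KirchbergUHF}. Enders and Shulman \cite{ES} proved that the LP passes to free products amalgamated over finite-dimensional subalgebras and that it holds for Exel's soft tori. It is now known that $C^*(F_2\times F_2)$ fails even the Local Lifting Property (LLP) \cite{Ioana, Ma, RoydorProduct}, and that the LLP does not imply the LP \cite{DongTao, Roydor}.

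How many essentially different non-nuclear C*-algebras with the LP are there? Ozawa \cite[Section 8]{Ozawa} observed that the non-nuclear examples known at the time were all equivalent to $C^*(F_\infty)$, each of the two being a cp complemented subquotient of the other. This suggests an analogue of the von Neumann--Day problem: does every non-nuclear C*-algebra with the LP contain a free group C*-algebra? The closest earlier result is due to Roydor \cite{Roydor}, who gave a positive answer at the level of finite-dimensional subspaces. He showed that the identity of $C^*(F_\infty)$ factors approximately, in the point-norm topology, through every separable unital non-nuclear C*-algebra with the LP.

\medskip

In this paper we settle the global problem, both for operator spaces and for C*-algebras. Our main result is the following. A linear map is called maximally bounded if it is bounded for maximal tensor norms (see section 2). Such maps are completely bounded.

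\medskip

\noindent {\bf Theorem} {\it Let $A$ be a separable C*-algebra. The following are equivalent:

\medskip

(i) $A$ is non-nuclear and has the LP;

\medskip

(ii) there is a maximally bounded linear bijection $A\to C^*(F_2)$ with maximally bounded inverse.

\medskip

\noindent In particular, all separable non-nuclear C*-algebras with the LP are completely isomorphic, with a universal bound on the isomorphism constant.}

\medskip

This is {\bf Theorem \ref{main}}. Together with Kirchberg's theorem it shows that, up to complete isomorphism, there are exactly two separable C*-algebras with the LP which are not of type I: the CAR algebra and $C^*(F_2)$ ({\bf Corollary \ref{two}}).

Once $C^*(F_2)$ is known to be a complemented subspace of $A$, the theorem follows by Pe{\l}czy\'nski's decomposition method \cite{Pelczynski}. The difficulty is to find this subspace. In general approximate factorization does not give even an embedding. For instance, the identity of the CAR algebra factors approximately through the compact operators, but the CAR algebra does not embed into them as a Banach space. We show that free groups behave differently, and that one sufficiently good approximate factorization is enough.

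\medskip

\noindent {\bf Theorem} {\it There is $d\in\mathbb N$ such that for every $\delta>0$ there is $\epsilon>0$ with the following property. If a ucp map $\Theta: C^*(F_d)\to C^*(F_d)$ moves each of the $d$ generators by at most $\epsilon$, then there are ucp maps $\Psi: C^*(F_2)\to C^*(F_d)$ and $\Phi: C^*(F_d)\to C^*(F_2)$ with
$$\|\Phi\circ\Theta\circ\Psi-\id_{C^*(F_2)}\|_{\mb}\le\delta.$$}

\noindent This is {\bf Theorem \ref{factorization}}. It applies to approximate factorizations through an arbitrary unital C*-algebra. We apply it to those provided by Roydor's theorem.

\medskip

The proof occupies sections 3--5. We think of $\Theta$ as a noisy channel and build an error-correcting code for it. In section 3 we show that a tracial von Neumann algebra generated by a Kazhdan group can be recovered from a noisy copy of its generators. Here we combine the rigidity of correspondences of Connes and Jones \cite{ConnesJones} with the dual map of Accardi and Cecchini \cite{AC}, whose use for decoding goes back to Barnum and Knill \cite{BK}. By a theorem of Chifan, Drimbe and Ioana \cite{CDI}, every separable tracial von Neumann algebra can be placed inside such an algebra.

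Norm estimates require us to treat non-tracial states as well, and this is done in section 4. We make the state periodic by a variant of Haagerup's reduction \cite{HJX} and move the data into a centralizer by adding a reference system, as in \cite{KMP}. Popa's theorem on free independence \cite{Popa} makes the encoding almost invisible on a given finite set. The decoders for different states are then glued together by sending a label through the same channel. Section 5 iterates this construction infinitely many times.

\medskip

In section 6 we show that for subalgebras the answer is negative.

\medskip

\noindent {\bf Theorem} {\it There is a separable unital non-nuclear C*-algebra with the LP such that none of its C*-subalgebras has $C^*(F_2)$ as a quotient.}

\medskip

\noindent This is {\bf Theorem \ref{example}}. So the equivalence observed by Ozawa fails in general, and one cannot take $\delta=0$ in the factorization theorem.

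\section{Preliminaries}

We write ucp for unital completely positive, and $\odot$ for the algebraic tensor product.

\begin{definition} A separable unital C*-algebra has the LP if every ucp map from it to a quotient $B/I$ of a unital C*-algebra lifts to a ucp map into $B$. A non-unital C*-algebra has the LP if its unitization does.
\end{definition}

The algebras $C^*(F_n)$, $n\le\infty$, and their tensor products with separable unital nuclear C*-algebras have the LP \cite{Kirchberg, KirchbergUHF}. Hence a separable unital C*-algebra has the LP if and only if its identity factors through $C^*(F_\infty)$ by ucp maps, and the LP passes to finite direct sums. By Arveson's theorem \cite{Arveson}, a separable unital C*-algebra has the LP if its identity is a point-norm limit of ucp factorizations through algebras with the LP.

Let $E\subset A$ and $E'\subset A'$ be closed subspaces of C*-algebras. Following \cite{PR}, for a linear map $u:E\to E'$ we put
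$$\|u\|_{\mb}=\sup_D\|\id_D\otimes u: D\odot E\to D\odot E'\|,$$
where $D$ runs over all C*-algebras and the norms are inherited from $D\otimes_{\max}A$ and $D\otimes_{\max}A'$. The map is {\it maximally bounded} (mb) if this number is finite. The mb-norm is complete, submultiplicative and lower semicontinuous for point-norm convergence. It dominates the cb-norm and equals $1$ on ucp maps between C*-algebras.

We will use the following results.

\begin{theorem}\label{Pisier} (Pisier \cite{PisierLP}) A separable C*-algebra $A$ has the LP if and only if, for every family $(D_i)$ of C*-algebras, the natural $\ast$-homomorphism $(\prod D_i)\otimes_{\max}A\to\prod(D_i\otimes_{\max}A)$ is isometric.
\end{theorem}

\begin{theorem}\label{Roydor} (Roydor \cite[Theorem A.mb]{Roydor}) Let $A$ be a separable unital non-nuclear C*-algebra with the LP. There are ucp maps $f_n:C^*(F_\infty)\to A$ and $g_n:A\to C^*(F_\infty)$ such that $g_nf_n\to\id$ in the point-norm topology.
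\end{theorem}

\begin{theorem}\label{CDI} (Chifan--Drimbe--Ioana \cite{CDI}) Let $\Gamma$ be a non-elementary hyperbolic group. Every tracial von Neumann algebra with separable predual has a trace-preserving embedding into a II$_1$ factor generated by a unitary representation of $\Gamma$.
\end{theorem}

\begin{theorem}\label{Popa} (Popa \cite{Popa}) Let $T$ be a II$_1$ factor with separable predual and $\omega$ a free ultrafilter on $\mathbb N$. There is a Haar unitary $u\in T^\omega$ which is free from $T$. In particular $T$ and $uTu^*$ are free.
\end{theorem}

Every ucp map $\Lambda:B\to D$ has the form $\Lambda(b)=\langle\xi,b\xi\rangle$, where $\xi$ is a vector in a Hilbert $D$-module with a unital left action of $B$. We call $\xi$ the {\it Stinespring vector} of $\Lambda$. We write $|\zeta|^2=\langle\zeta,\zeta\rangle\in D$. A coefficient $b\mapsto\langle\zeta_1,b\zeta_2\rangle$ has mb-norm at most $\|\zeta_1\|\|\zeta_2\|$. Hence
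\begin{equation}\label{vectors}\|\langle\xi,\cdot\,\xi\rangle-\langle\zeta,\cdot\,\zeta\rangle\|_{\mb}\le2\|\xi-\zeta\|\quad\text{if } |\xi|=|\zeta|=1.\end{equation}
Suppose $B=D$ and $g$ is a unitary with $\|\Lambda(g)-g\|\le\epsilon$. Then $\|g\xi-\xi g\|\le\sqrt{2\epsilon}$. So for a word $w$ of length $n$ in such unitaries and their inverses,
\begin{equation}\label{words}\|\Lambda(w)-w\|\le n\sqrt{2\epsilon}.\end{equation}

The next four lemmas are standard.

\begin{lemma}\label{glue} Let $\rho_1,\ldots,\rho_m:B_0\to B$ and $\Xi:B\to D$ be ucp, and let $p_1,\ldots,p_m\in B$ be positive with sum $1$. Put $\rho=\sum_kp_k^{1/2}\rho_k(\cdot)p_k^{1/2}$. Then for each $l$
$$\|\Xi\rho-\Xi\rho_l\|_{\mb}\le3\|\Xi(1-p_l)\|^{1/2}.$$
\end{lemma}
\begin{proof} Let $\xi\in\mathcal E$ be the Stinespring vector of $\Xi$. The two maps are the compositions of $\oplus_k\rho_k$ with the maps on $B^m$ given by the vectors $\xi'=(p_k^{1/2}\xi)_k$ and $\xi''=(\delta_{kl}\xi)_k$ of $\mathcal E^m$. We have $|\xi'-\xi''|^2=2-2\Xi(p_l^{1/2})\le2\Xi(1-p_l)$, so (\ref{vectors}) applies.
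\end{proof}

\begin{lemma}\label{Kaplansky} Let $B$ be separable and unital with the LP, and let $D$ be a weakly dense unital C*-subalgebra of a von Neumann algebra $M$. Every ucp map $B\to M$ is a pointwise $\ast$-strong limit of ucp maps $B\to D$.
\end{lemma}
\begin{proof} Consider the C*-algebra of bounded $\ast$-strongly convergent nets in $D$, indexed by the $\ast$-strong neighborhoods of $0$ in $M$. By Kaplansky's theorem the limit map onto $M$ is surjective. Lift the given map to this algebra.
\end{proof}

\begin{lemma}\label{minimax} Let $\mathcal S$ be a set of self-adjoint elements of a unital C*-algebra and $c\in\mathbb R$. Suppose that for each state $\varphi$ there is $a\in\mathcal S$ with $\varphi(a)<c$. Then some convex combination of elements of $\mathcal S$ is at most $c1$.
\end{lemma}
\begin{proof} Otherwise we separate the convex hull of $\mathcal S$ from the open convex set of self-adjoint elements with spectrum in $(-\infty,c)$. The normalized separating functional is a state which is at least $c$ on $\mathcal S$.
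\end{proof}

\begin{lemma}\label{continuity} Let $B$ be a unital C*-algebra generated by a finite set $\mathcal G$, let $J$ be the ideal generated by a finite set $\mathcal R$, and let $e\in J$. For each $\delta>0$ there is $\eta>0$ such that $\|\Xi(e)\|\le\delta$ for every ucp map $\Xi$ on $B$ for which the elements
$$\Xi(g^*g)-\Xi(g)^*\Xi(g),\quad\Xi(gg^*)-\Xi(g)\Xi(g)^*,\quad\Xi(a)\qquad(g\in\mathcal G,\ a\in\mathcal R)$$
have norm at most $\eta$.
\end{lemma}
\begin{proof} A sequence of counterexamples $\Xi_n:B\to D_n$ with $\eta=1/n$ gives a ucp map into $\prod D_n/\oplus D_n$. Its multiplicative domain contains $\mathcal G$, so it is a $\ast$-homomorphism. It vanishes on $\mathcal R$ but not on $e$, a contradiction.
\end{proof}

\section{Decoding by means of property (T)}

We fix a torsion-free cocompact lattice $\Gamma$ in $Sp(2,1)$, with generators $s_1,\ldots,s_r$. It is non-elementary hyperbolic, residually finite and has property (T) \cite{BHV}. So there is $\kappa\ge1$ such that, for every vector $\xi$ in a unitary representation of $\Gamma$,
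\begin{equation}\label{Kazhdan}\|\xi-P\xi\|^2\le\kappa\max_j\|s_j\xi-\xi\|^2,\end{equation}
where $P$ is the projection onto the invariant vectors.

Let $F$ be the free group on the set
$$S=\{x_1,x_2\}\cup\{y_1,\ldots,y_r\}\cup\{z_1,\ldots,z_r\}$$
of $d=2r+2$ generators, and let $\C=C^*(F)$. We write $F_X$, $F_{XY}$, $F_Z$ for the subgroups generated by the indicated letters, and $\C_X,\C_{XY},\C_Z\subset\C$ for their full C*-algebras. The $x$'s will carry the data, the $y$'s the code, and the $z$'s a label. For a ucp map $\Theta:\C\to\C$ put
$$\Delta(\Theta)=\max_{g\in S}\|\Theta(g)-g\|.$$
Throughout, $0<\epsilon\le1$.

\begin{lemma}\label{decode} Let $\psi$ be a faithful normal state on a von Neumann algebra $\tilde N$, let $\nu$ be a unitary representation of $\Gamma$ in the centralizer of $\psi$, and put $T=\nu(\Gamma)''$. Let $M$ be a von Neumann algebra and $\phi:M\to\tilde N$ a normal ucp map. Suppose there are contractions $a_j\in M$ with $\|\phi(a_j)-\nu(s_j)\|\le\epsilon$, $j=1,\ldots,r$.

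Then there are a normal ucp map $R:T\to M$ and a contraction $b\in\tilde N$ such that $\psi(b)\ge1-4\kappa\epsilon$ and the map $t\mapsto\phi(R(t))-b^*tb$ is completely positive on $T$.
\end{lemma}
\begin{proof} Put $M$ in standard form with conjugation $J$. Let $\Omega$ be the vector of the positive cone which implements $\psi\phi$, and let $e\in M$ be the support of $\psi\phi$. Since the cone is self-dual, the sesquilinear form
$$(m,n)=\langle mJnJ\Omega,\Omega\rangle$$
on $M$ is positive semidefinite.

Let $\tau=\psi|_T$ and let $E:\tilde N\to T$ be the $\psi$-preserving expectation. The functional $m\otimes t^{op}\mapsto\tau(E\phi(m)t)=\psi(\phi(m)t)$ on $M\odot T^{op}$ is positive and separately normal. By the Radon--Nikodym theorem in the commutant $JMJ$, there is a normal completely positive map $R_0:T\to eMe$ with $R_0(1)=e$ and $(m,R_0(t))=\psi(\phi(m)t^*)$. Then $R=R_0+\tau(\cdot)(1-e)$ is ucp and satisfies the same identity. Write $\nu_j=\nu(s_j)$. Since $(a_j,a_j)\le1$, the Cauchy--Schwarz inequality gives
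\begin{equation}\label{Petz}\psi(\phi R(\nu_j)\nu_j^*)=(R\nu_j,R\nu_j)\ge|(a_j,R\nu_j)|^2=|\psi(\phi(a_j)\nu_j^*)|^2\ge1-2\epsilon.\end{equation}

Represent $\tilde N$ on $L^2(\tilde N,\psi)$ with cyclic vector $\Omega_\psi$, and write $\phi R=V^*\Pi(\cdot)V$ with $\Pi$ a normal representation of $T$ and $V$ an isometry. Let $\mathcal X$ be the weakly closed span of $\Pi(T)V\tilde N$. Since $\mathcal X^*\mathcal X\subset\tilde N$ and $\psi$ is faithful, $\|W\|_\psi=\|W\Omega_\psi\|$ is a pre-Hilbert norm on $\mathcal X$. The formula $\gamma\cdot W=\Pi(\nu(\gamma))W\nu(\gamma)^*$ defines an action of $\Gamma$ on $\mathcal X$. It preserves this norm because $\nu(\gamma)$ lies in the centralizer. By (\ref{Petz}), $\|s_j\cdot V-V\|_\psi^2\le4\epsilon$. By (\ref{Kazhdan}), in the completion of $\mathcal X$ we have $\|V-PV\|_\psi^2\le4\kappa\epsilon$.

The vector $PV$ is a $\|\cdot\|_\psi$-limit of convex combinations of the isometries $\gamma\cdot V$. Taking a weak cluster point of these, we see that $PV$ is a contraction $W\in\mathcal X$. By invariance and normality, $\Pi(t)W=Wt$ for all $t\in T$. Put $b=W^*V$. Then $\psi(b)=\|PV\|_\psi^2\ge1-4\kappa\epsilon$. Finally $WW^*$ commutes with $\Pi(T)$, so
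$$\phi R(t)-b^*tb=V^*\Pi(t)(1-WW^*)V$$
is completely positive in $t$.
\end{proof}

Our first application is that any number of labels can be sent through $\Theta$, with an error which does not depend on their number.

Since $\Gamma$ is infinite and residually finite, it has pairwise inequivalent irreducible representations $\nu_l:\Gamma\to M_{n_l}$, $l\in\mathbb N$. We view them as representations of $\C_Z$ via $z_j\mapsto\nu_l(s_j)$. Let $\tau_l=\tr\circ\nu_l$, where $\tr$ is the normalized trace. After passing to a subsequence, $\tau_l$ converges weak* to a state $\tau_\infty$. Let $q:\C\to\C_{XY}\otimes_{\min}\C_Z$ be the canonical surjection, and put
$$\lambda_l=(\id\otimes\tau_l)\circ q:\C\to\C_{XY},\qquad l\in\mathbb N\cup\{\infty\}.$$
These maps are ucp and fix $\C_{XY}$, and $\lambda_l\to\lambda_\infty$ in the point-norm topology.

\begin{lemma}\label{labels} Let $\Theta:\C\to\C$ be ucp with $\Delta(\Theta)\le\epsilon$, and let $L\subset\mathbb N$ be finite and non-empty. There are positive $p_l\in\C$, $l\in L$, with sum $1$ such that $\|\lambda_l\Theta(1-p_l)\|\le9\kappa\epsilon$ for all $l\in L$.
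\end{lemma}
\begin{proof} As $(p_l)$ varies, the elements $(\lambda_l\Theta(1-p_l))_{l\in L}$ form a convex subset of $\oplus_L\C_{XY}$. By Lemma \ref{minimax} it suffices, given states $\varphi_l$ on $\C_{XY}$ and a probability vector $(t_l)$, to find $(p_l)$ with
\begin{equation}\label{success}\sum_lt_l\,\varphi_l\lambda_l\Theta(p_l)>1-9\kappa\epsilon.\end{equation}
We may assume that all $t_l>0$. Apply Lemma \ref{decode} with $\tilde N=T=\oplus_LM_{n_l}$, $\psi=\sum t_l\tr$, $\nu=\oplus\nu_l$, $M=\C^{**}$, $a_j=z_j$, and $\phi$ the normal extension of $\oplus_l(\varphi_l\otimes\nu_l)q\Theta$. Let $e_l$ be the unit of $M_{n_l}$. For $p_l=R(e_l)\in\C^{**}$ the left side of (\ref{success}) equals
$$\sum_l\psi(\phi R(e_l)e_l)\ge\sum_l\psi(b^*e_lbe_l)=\psi(b^*b)\ge\psi(b)^2\ge1-8\kappa\epsilon.$$
Lemma \ref{Kaplansky}, with $B=\mathbb C^L$, allows us to move the $p_l$ into $\C$.
\end{proof}

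\section{Error correction}

In this section we show that a map with small $\Delta$ can be composed with two ucp maps so that the result is mb-close to a map with arbitrarily small $\Delta$.

\subsection{Almost central vectors}

Let $N$ be a C*-algebra containing $\C$ unitally, and let $\Lambda:\C\to N$ be ucp with Stinespring vector $\xi$. For $f=\sum_ic_i\otimes c_i'\in\C\odot\C$ and $K>0$ put $\xi_f=\sum_ic_i\xi c_i'$ and
$$D_K(\Lambda,f)=|\xi-\xi_f|^2+K\sum_{g\in S}|g\xi_f-\xi_fg|^2\in N_+.$$
This is a finite sum of terms $a\Lambda(c)a'$, where $a,c,a'\in\C$ depend only on $f$ and $K$. So it depends continuously on $\Lambda$ in the point-norm topology, and in the point-ultraweak topology if $N$ is a von Neumann algebra.

\begin{lemma}\label{witness} Let $\C$ be weakly dense in a von Neumann algebra $N$, and let $\varphi$ be a normal state on $N$. Let $(\Lambda_{ij}):\C\to M_2(N)$ be completely positive, with $\Lambda_{11}$ and $\Lambda_{22}$ unital. Then
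$$\inf_f\varphi(D_K(\Lambda_{11},f))\le2\re\varphi(1-\Lambda_{21}(1))+2K\sum_{g\in S}\re\varphi(1-g^*\Lambda_{22}(g)).$$
\end{lemma}
\begin{proof} Represent $N$ on $H$ so that $\varphi$ is given by a vector $\Omega$. By Stinespring's theorem $\Lambda_{ij}=V_i^*\Pi(\cdot)V_j$, where $\Pi$ is a representation on some $H'$ and $V_1,V_2:H\to H'$ are isometries. For $W:H\to H'$ put
$$\ell(W)=\|(V_1-W)\Omega\|^2+K\sum_{g\in S}\|(\Pi(g)W-Wg)\Omega\|^2.$$
The right side of the inequality is $\ell(V_2)$. The left side is the infimum of $\ell$ on the span of $\Pi(\C)V_1\C$. Since $\ell$ is strongly continuous, this is also its infimum on the strong closure of $\mathcal X=\operatorname{span}\Pi(\C)V_1N$.

Let $P$ be the projection onto the closed span of $\mathcal XH$. It lies in the strong closure of the $\ast$-algebra $\operatorname{span}\mathcal X\mathcal X^*$. Since $\mathcal X^*V_2\subset N$, the operator $PV_2$ lies in the strong closure of $\mathcal X$. Since $P$ commutes with $\Pi(\C)$ and $PV_1=V_1$, we have $\ell(PV_2)\le\ell(V_2)$.
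\end{proof}

\subsection{Correction in one state}

\begin{proposition}\label{local} Let $\Xi:\C\to\C_{XY}$ be ucp with $\|\Xi(y_j)-y_j\|\le\epsilon$ for all $j$. Let $\mathcal W\subset F_{XY}$ be finite, $K>0$, and $\varphi$ a state on $\C$. Then there are ucp maps $\theta:\C_{XY}\to\C$ and $\rho:\C\to\C$, a tensor $f\in\C\odot\C$, and elements $c_w\in\C_X$, $w\in\mathcal W$, such that $c_w=w$ for $w\in\mathcal W\cap F_X$ and
\begin{equation}\label{cost}\varphi\Big(D_K(\theta\Xi\rho,f)+K\sum_{w\in\mathcal W}|\theta(w)-c_w|^2\Big)<33\kappa\epsilon.\end{equation}
\end{proposition}
\begin{proof} Fix $\eta>0$ with $K(2d+|\mathcal W|)\eta<\kappa\epsilon$. Let $N$ be the weak closure of $\C$ in a faithful representation on a separable Hilbert space in which $\varphi$ is a vector state. Choose a faithful normal state $\varphi_0$ on $N$ with $\varphi\le2\varphi_0$. We refer to \cite{Takesaki} for modular theory.

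\medskip

{\it Step 1: a periodic state.} Let $t_0=2\pi/\log2$. Let $N_1$ be the crossed product of $N$ by the single automorphism $\sigma^{\varphi_0}_{t_0}$, with implementing unitary $u_0$ and canonical expectation $E_1:N_1\to N$. The modular group of $\hat\varphi=\varphi_0E_1$ extends $\sigma^{\varphi_0}$ and fixes $u_0$. Hence $\sigma^{\hat\varphi}_{t_0}=\operatorname{Ad}u_0$. Choose $h\in W^*(u_0)$ with $1\le h\le2$ and $h^{it_0}=u_0^*$, and put $\varphi_1=\hat\varphi(h\,\cdot)/\hat\varphi(h)$. The modular group of $\varphi_1$ is $\sigma_t=\operatorname{Ad}h^{it}\circ\sigma_t^{\hat\varphi}$. Therefore
\begin{equation}\label{periodic}\sigma_{t_0}=\id\quad\text{and}\quad\varphi E_1\le4\varphi_1.\end{equation}
For $a\in N_1$ and $j\in\mathbb Z$ let $a_{(j)}=t_0^{-1}\int_0^{t_0}2^{-ijt}\sigma_t(a)\,dt$.

\medskip

{\it Step 2: moving $N_1$ into a centralizer.} Let $\chi$ be the state on $M_2^{\otimes n}$ with density $\operatorname{diag}(1/3,2/3)^{\otimes n}$. It is the average of the vector states $\chi_v$, where $v$ runs over the set $\mathcal V$ of the $2^n$ vectors $\bigotimes_{1}^n(\sqrt{1/3},\pm\sqrt{2/3})$. Each $v\in\mathcal V$ can be written as
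$$v=\sum_{k=0}^n\beta_k^{1/2}v_k,\qquad\beta_k=\binom nk2^k3^{-n},$$
where $v_k$ is a unit eigenvector of the density with eigenvalue $2^k3^{-n}$.

Let $B=N_1\otimes M_2^{\otimes n}$ and $\psi_0=\varphi_1\otimes\chi$. The modular group of $\psi_0$ has period $t_0$. Averaging over it gives the $\psi_0$-preserving expectation $E_Q$ onto the centralizer $Q$ of $\psi_0$. For $v\in\mathcal V$ and $a\in N_1$ put
$$\iota_v(a)=\sum_{k,l=0}^na_{(l-k)}\otimes v_kv_l^*+\varphi_1(a)\,1\otimes\Big(1-\sum_{k=0}^nv_kv_k^*\Big).$$
The first sum equals $E_Q(a\otimes\tilde v\tilde v^*)$, where $\tilde v=\sum v_k$. So $\iota_v$ is a ucp map from $N_1$ to $Q$. Moreover
$$(\id\otimes\chi_v)\iota_v(a)=\frac1{t_0}\int_0^{t_0}\Big|\sum_k\beta_k^{1/2}2^{ikt}\Big|^2\sigma_t(a)\,dt=:\mu_n(a)$$
does not depend on $v$. The kernel here is a probability density on $\mathbb R/t_0\mathbb Z$. Its first Fourier coefficient $\sum_k(\beta_k\beta_{k+1})^{1/2}$ tends to $1$ as $n\to\infty$, since $\sum_k|\beta_k-\beta_{k+1}|\le2\max_k\beta_k\to0$. So the kernels converge to the point mass at $0$, and $\mu_n(a)\to a$ ultraweakly. We fix $n$ such that
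\begin{equation}\label{frame}|\varphi(1-g^*E_1\mu_n(g))|<\eta,\qquad g\in S.\end{equation}

\medskip

{\it Step 3: encoding.} By Theorem \ref{CDI}, $Q\bar\otimes L(\mathbb Z)$ has a trace-preserving embedding into a II$_1$ factor $(T,\tau)$ generated by a representation $\nu_0$ of $\Gamma$. In particular $T$ contains a Haar unitary $p$ commuting with $Q$. Let $\tilde N=B\ast_QT$ be the von Neumann algebraic amalgamated free product (see \cite{Ueda}). Let $E_Q$ and $E_B$ denote its canonical expectations onto $Q$ and $B$. The state $\psi=\tau E_Q=\psi_0E_B$ is faithful and normal. There is a $\psi$-preserving expectation onto $T$ and $\psi|_T=\tau$, so $T$ lies in the centralizer of $\psi$. We regard $\C\subset N\subset N_1\subset B\subset\tilde N$, and we define normal ucp maps
$$\theta_v=E_1\circ(\id\otimes\chi_v)\circ E_B:\tilde N\to N,\qquad v\in\mathcal V.$$
They restrict to the identity on $N$.

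Let $u\in T^\omega$ be as in Theorem \ref{Popa}, represented by unitaries $u_m\in T$. Write $t^{(m)}=u_mtu_m^*$ for $t\in T$. Define $\ast$-homomorphisms $\pi_m:\C_{XY}\to\tilde N$ by $\pi_m(x_i)=x_i$ and $\pi_m(y_j)=\nu_0(s_j)^{(m)}$.

\medskip

{\it Claim:} For each $w\in F_{XY}$ there is $c_w\in\mathbb C[F_X]$ such that $E_B\pi_m(w)\to c_w$ strongly as $m\to\omega$. For $w\in F_X$ we have $c_w=w$.

\medskip

{\it Proof of Claim:} Center the letters of $w$ in the algebraic free product of $(\mathbb C[F_X],\psi)$ and $(T,\tau)$. This writes $\pi_m(w)$ as a fixed element $c_w\in\mathbb C[F_X]$ plus a fixed linear combination of products
$$a_0t_1^{(m)}a_1\cdots a_{k-1}t_k^{(m)}a_k,\qquad k\ge1,$$
where $a_i\in\mathbb C[F_X]$, $t_i\in T$, all $\tau(t_i)=0$, and $\psi(a_i)=0$ for $0<i<k$. We show that the image of such a product under $E_B$ tends to $0$ strongly. Since $E_B$ is $B$-bimodular, we can assume $a_0=a_k=1$.

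Write each inner letter as $a_i=q_i+a_i^\circ$ with $q_i=E_Q(a_i)$, so that $\tau(q_i)=0$. After expanding we obtain a sum of products
\begin{equation}\label{product}w_1b_1w_2\cdots b_{l-1}w_l.\end{equation}
Here the $b_i\in B\cap\ker E_Q$ do not depend on $m$. Each $w_i=w_i(m)\in T$ is an alternating product of letters $t^{(m)}$ and $q$ which begins and ends with a letter $t^{(m)}$. By the freeness of $T$ and $uTu^*$, the elements $(p^jw_i(m)p^{-j})_m$, $j\in\mathbb Z$, of $T^\omega$ are pairwise orthogonal. Since $p$ commutes with $Q$, for every $J\in\mathbb N$ we get
$$\lim_{m\to\omega}\|E_Q(w_i)\|_2\le\lim_{m\to\omega}\Big\|\frac1J\sum_{j=1}^Jp^jw_ip^{-j}\Big\|_2=J^{-1/2}\lim_{m\to\omega}\|w_i\|_2.$$
So $E_Q(w_i)\to0$ strongly. A bounded strongly null sequence stays strongly null when it is multiplied on the left by a bounded sequence, or on the right by a fixed element or by a bounded sequence from the centralizer of $\psi$. So in (\ref{product}) we may replace each $w_i$ by $w_i-E_Q(w_i)$. The result is a reduced word of $B\ast_QT$ with a letter from $T$, and $E_B$ vanishes on it. This proves the claim.

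\medskip

Since $\mathcal V$ and $\mathcal W$ are finite, we can fix $m$ such that $\pi=\pi_m$ satisfies
\begin{equation}\label{hidden}\varphi(|\theta_v\pi(w)-c_w|^2)<\eta,\qquad v\in\mathcal V,\ w\in\mathcal W.\end{equation}
The representation $\nu=u_m\nu_0u_m^*$ still generates $T$, and $\pi(y_j)=\nu(s_j)$.

\medskip

{\it Step 4: decoding.} Let $\phi:\C^{**}\to\tilde N$ be the normal extension of $\pi\Xi$. Lemma \ref{decode}, with $a_j=y_j$, gives $R:T\to\C^{**}$ and $b\in\tilde N$. By (\ref{periodic}), the average of the states $\varphi\theta_v$ is $(\varphi E_1\otimes\chi)E_B\le4\psi$. Since $\re(1-b)\ge0$, there is $v\in\mathcal V$ with
$$\re\varphi\theta_v(1-b)\le16\kappa\epsilon.$$
The map
$$t\mapsto\begin{pmatrix}\phi R(t)&b^*t\\tb&t\end{pmatrix}=\begin{pmatrix}b^*\\1\end{pmatrix}t\begin{pmatrix}b&1\end{pmatrix}+\begin{pmatrix}\phi R(t)-b^*tb&0\\0&0\end{pmatrix}$$
is completely positive on $T$. Composing it with $\iota_v|_\C$ and with $\theta_v$ entrywise, we get a completely positive map $(\Lambda_{ij}):\C\to M_2(N)$ such that
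$$\Lambda_{11}=\theta_v\phi R\iota_v|_\C,\qquad\Lambda_{21}(1)=\theta_v(b),\qquad\Lambda_{22}=E_1\mu_n|_\C.$$
By Lemma \ref{witness}, (\ref{frame}), (\ref{hidden}) and the choice of $\eta$, there is $f\in\C\odot\C$ with
$$\varphi\Big(D_K(\Lambda_{11},f)+K\sum_{w\in\mathcal W}|\theta_v\pi(w)-c_w|^2\Big)<33\kappa\epsilon.$$
We now use Lemma \ref{Kaplansky} twice, keeping this strict inequality. First we replace $R\iota_v|_\C:\C\to\C^{**}$ by a ucp map $\rho:\C\to\C$, so that $\Lambda_{11}$ becomes $\theta_v\pi\Xi\rho$. Then we replace $\theta_v\pi:\C_{XY}\to N$ by a ucp map $\theta:\C_{XY}\to\C$. This gives (\ref{cost}).
\end{proof}

\subsection{Correction in norm}

\begin{proposition}\label{step} For every $\delta>0$ there is $\epsilon>0$ with the following property. Let $\Theta:\C\to\C$ be ucp with $\Delta(\Theta)\le\epsilon$, let $\mathcal F\subset\C$ be finite and let $\epsilon'>0$. Then there are ucp maps $\theta,\rho,\Theta':\C\to\C$ such that

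\medskip

(a) $\Delta(\Theta')\le\epsilon'$ and $\|\theta\Theta\rho-\Theta'\|_{\mb}\le\delta$;

\medskip

(b) $\operatorname{dist}(\theta(a),\C_X)<\epsilon'$ for $a\in\mathcal F$, and $\|\theta(a)-a\|<\epsilon'$ for $a\in\mathcal F\cap\C_X$;

\medskip

(c) $\|\rho(x_i)-x_i\|\le\delta$ for $i=1,2$.
\end{proposition}
\begin{proof} We first choose $\epsilon$. Let $\mathcal B$ be the universal unital C*-algebra generated by unitaries $u_1,u_2$ and contractions $a_1,a_2$. From a quasicentral approximate unit of the ideal generated by $a_1-u_1$ and $a_2-u_2$ we pick $0\le e_0\le1$ with
\begin{equation}\label{Egorov}\|(1-e_0)^{1/2}a_i(1-e_0)^{1/2}+e_0^{1/2}u_ie_0^{1/2}-u_i\|\le\delta,\qquad i=1,2.\end{equation}
By Lemma \ref{continuity} there is $\eta>0$ such that a ucp map $\Xi$ on $\mathcal B$ satisfies $\|\Xi(e_0)\|\le(\delta/6)^2$ whenever, for $i=1,2$, the elements $\Xi(u_i)$ and $\Xi(a_i)$ lie within $\eta$ of a common unitary. Choose $\epsilon$ with
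$$33\sqrt{\kappa\epsilon}+2\epsilon\le\min(\eta,\delta/2,1).$$

Now let $\Theta$, $\mathcal F$ and $\epsilon'$ be given. By linearity and density we can assume that $\{x_1,x_2\}\subset\mathcal F\subset F$, and also that $\epsilon'\le\epsilon$. For $a\in F$ let $a_{XY}$ and $a_Z$ be its images under the canonical retractions onto $F_{XY}$ and $F_Z$. Then $\lambda_l(a)=\tau_l(a_Z)a_{XY}$. Let $\mathcal W=\{a_{XY}:a\in\mathcal F\}$. Below $K$ is a large number depending only on $\epsilon'$.

Apply Proposition \ref{local} to $\Xi=\lambda_\infty\Theta$ and every state, and then apply Lemma \ref{minimax}. We get a probability vector $(t_i)_{i=1}^m$ and data $\theta_i,\rho_i,f_i,c_{i,w}$ for which the corresponding convex combination of the elements in (\ref{cost}) is at most $33\kappa\epsilon$. Since $\lambda_l\to\lambda_\infty$, there are {\it distinct} labels $l_1,\ldots,l_m\in\mathbb N$ such that $|\tau_{l_i}(a_Z)-\tau_\infty(a_Z)|<\epsilon'/2$ for $a\in\mathcal F$ and, with $\Lambda_i=\theta_i\lambda_{l_i}\Theta\rho_i$,
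\begin{equation}\label{global}\sum_it_i\Big(D_K(\Lambda_i,f_i)+K\sum_{w\in\mathcal W}|\theta_i(w)-c_{i,w}|^2\Big)\le\alpha^2,\qquad\alpha:=6\sqrt{\kappa\epsilon}\le\frac12.\end{equation}

Put $\theta=\sum_it_i\theta_i\lambda_{l_i}$. By (\ref{global}) and the convexity of $|\cdot|^2$,
$$\Big\|\sum_it_i(\theta_i(w)-c_{i,w})\Big\|\le K^{-1/2},\qquad w\in\mathcal W.$$
So for $a\in\mathcal F$ the element $\theta(a)$ lies within $\epsilon'/2+K^{-1/2}$ of $\tau_\infty(a_Z)\sum_it_ic_{i,a_{XY}}$. The latter belongs to $\C_X$, and it equals $a$ if $a\in F_X$. This gives (b) for large $K$.

Let $\xi_i$ be the Stinespring vector of $\Lambda_i$. Put $\xi=\oplus_it_i^{1/2}\xi_i$ and $\zeta=\oplus_it_i^{1/2}(\xi_i)_{f_i}$. By (\ref{global}),
$$\|\xi-\zeta\|\le\alpha\quad\text{and}\quad\|g\zeta-\zeta g\|\le K^{-1/2},\qquad g\in S.$$
Hence $1-\alpha\le|\zeta|\le1+\alpha$ and $\|[g,|\zeta|^2]\|\le3K^{-1/2}$. The vector $\zeta'=\zeta|\zeta|^{-1}$ satisfies $|\zeta'|=1$ and $\|\zeta'-\xi\|\le2\alpha$. By holomorphic functional calculus $\|g\zeta'-\zeta'g\|\le CK^{-1/2}$ for an absolute constant $C$. So for large $K$ the ucp map $\Theta'=\langle\zeta',\cdot\,\zeta'\rangle$ satisfies $\Delta(\Theta')\le\epsilon'$. By (\ref{vectors}),
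$$\Big\|\sum_it_i\Lambda_i-\Theta'\Big\|_{\mb}\le4\alpha=24\sqrt{\kappa\epsilon}.$$

Let $p_{l_i}$ be given by Lemma \ref{labels} for $L=\{l_1,\ldots,l_m\}$, and put $\rho_0=\sum_ip_{l_i}^{1/2}\rho_i(\cdot)p_{l_i}^{1/2}$. By Lemma \ref{glue}, $\|\lambda_{l_i}\Theta\rho_0-\lambda_{l_i}\Theta\rho_i\|_{\mb}\le9\sqrt{\kappa\epsilon}$ for each $i$. Therefore
\begin{equation}\label{almost}\|\theta\Theta\rho_0-\Theta'\|_{\mb}\le33\sqrt{\kappa\epsilon}\le\delta/2.\end{equation}

It remains to arrange (c). Let $e\in\C$ be the image of $e_0$ under the $\ast$-homomorphism given by $u_i\mapsto x_i$, $a_i\mapsto\rho_0(x_i)$. By (b) and (\ref{almost}), both $\theta\Theta(x_i)$ and $\theta\Theta\rho_0(x_i)$ lie within $\eta$ of $x_i$. Hence $\|\theta\Theta(e)\|\le(\delta/6)^2$. Put
$$\rho(c)=(1-e)^{1/2}\rho_0(c)(1-e)^{1/2}+e^{1/2}ce^{1/2},\qquad c\in\C.$$
Then (c) follows from (\ref{Egorov}). By Lemma \ref{glue}, $\|\theta\Theta\rho-\theta\Theta\rho_0\|_{\mb}\le\delta/2$. Together with (\ref{almost}) this gives (a).
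\end{proof}

\section{A characterization of the LP in terms of linear isomorphisms}

\subsection{Factorization of the identity}

Recall that $\C=C^*(F_d)$ and $\C_X=C^*(F_2)$.

\begin{theorem}\label{factorization} For every $\delta>0$ there is $\epsilon>0$ such that for every ucp map $\Theta:\C\to\C$ with $\Delta(\Theta)\le\epsilon$ there are ucp maps $\Psi:\C_X\to\C$ and $\Phi:\C\to\C_X$ with $\|\Phi\Theta\Psi-\id_{\C_X}\|_{\mb}\le\delta$.
\end{theorem}
\begin{proof} Let $\delta_k=4^{-k}\delta$ for $k\ge1$, and let $\epsilon_k\le2^{-k}$ correspond to $\delta_k$ in Proposition \ref{step}. Put $\epsilon=\epsilon_1$ and $\Theta_1=\Theta$. Enumerate $F=\{w_1,w_2,\ldots\}$. We construct ucp maps $\theta_k,\rho_k,\Theta_{k+1}$ with $\Delta(\Theta_{k+1})\le\epsilon_{k+1}$, and elements $c_{j,k}\in\C_X$ for $j\le k$. We write
$$\Phi_k=\theta_k\cdots\theta_1,\qquad\Psi_k=\rho_1\cdots\rho_k,\qquad\Phi_0=\id.$$
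At step $k$ we apply Proposition \ref{step} to $\Theta_k$ with $\delta_k$, with $\epsilon'=\epsilon_{k+1}$, and with
$$\mathcal F=\{\Phi_{k-1}(w_j):j\le k\}\cup\{c_{j,k-1}:j<k\}.$$
This gives $\theta_k,\rho_k,\Theta_{k+1}$. By (b) we can choose $c_{j,k}\in\C_X$ with $\|\Phi_k(w_j)-c_{j,k}\|<2^{-k}$ for $j\le k$.

By (b) at the next step, $\|\theta_{k+1}(c_{j,k})-c_{j,k}\|<2^{-k}$. Hence
$$\|\Phi_{k+1}(w_j)-\Phi_k(w_j)\|\le3\cdot2^{-k},\qquad j\le k.$$
So $\Phi_k$ converges point-norm to a ucp map $\Phi$ with values in $\C_X$. For $w\in F_X$ of length $n$, (c) and (\ref{words}) give
$$\|\Psi_{k+1}(w)-\Psi_k(w)\|\le\|\rho_{k+1}(w)-w\|\le n\sqrt{2\delta_{k+1}}.$$
So $\Psi_k|_{\C_X}$ converges point-norm to a ucp map $\Psi$.

By (a) and induction, $\|\Phi_k\Theta\Psi_k-\Theta_{k+1}\|_{\mb}\le\delta_1+\cdots+\delta_k\le\delta$. By (\ref{words}), $\Theta_k\to\id$ point-norm. Restricting to $\C_X$ and using the lower semicontinuity of the mb-norm, we obtain the statement.
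\end{proof}

\begin{corollary}\label{complemented} Let $A$ be a separable unital non-nuclear C*-algebra with the LP, and let $\delta>0$. There are ucp maps $\Psi:C^*(F_2)\to A$ and $\Phi:A\to C^*(F_2)$ with $\|\Phi\Psi-\id\|_{\mb}\le\delta$.
\end{corollary}
\begin{proof} Let $f_n,g_n$ be as in Theorem \ref{Roydor}, and let $E:C^*(F_\infty)\to\C$ be the conditional expectation. For large $n$, Theorem \ref{factorization} applies to $\Theta=Eg_nf_n|_\C$, which factors through $A$.
\end{proof}

\subsection{The isomorphism theorem}

For closed subspaces $E,E'$ of C*-algebras we write $E\simeq E'$ if there is an mb bijection between them with mb inverse. We write $E\prec E'$ if $\id_E$ is a composition of mb maps $E\to E'\to E$. In that case $E'\simeq E\oplus Y$, where $Y$ is the kernel of the second map. Finite direct sums and $c_0$-sums commute with maximal tensor products. So $E\simeq E'$ implies $c_0(E)\simeq c_0(E')$.

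\begin{theorem}\label{main} A separable C*-algebra $A$ is non-nuclear and has the LP if and only if $A\simeq C^*(F_2)$. In this case the isomorphism $u$ can be chosen with $\|u\|_{\mb}\|u^{-1}\|_{\mb}$ bounded by a universal constant.
\end{theorem}
\begin{proof} Suppose $A\simeq C^*(F_2)$. The $\ast$-homomorphisms of Theorem \ref{Pisier} are isometric for $C^*(F_2)$. So for $A$ they are bounded below, and hence isometric. Thus $A$ has the LP. The isomorphism preserves both minimal and maximal tensor norms up to a constant, and $C^*(F_2)$ is not nuclear. So $A$ is not nuclear.

\medskip

Conversely, let $A$ be non-nuclear with the LP, and put $U=c_0(C^*(F_2))$. Every separable C*-algebra $B$ with the LP satisfies $B\prec C^*(F_2)$. Indeed, $B$ is complemented in its unitization, the identity of the unitization factors through $C^*(F_\infty)$, and $C^*(F_\infty)$ embeds into $C^*(F_2)$ with a conditional expectation. In particular
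$$A\prec C^*(F_2)\prec U\quad\text{and}\quad U\prec C(\mathbb N\cup\{\infty\})\otimes C^*(F_2)\prec C^*(F_2).$$

Next we show that $U\prec A$. If $A$ is unital, apply Corollary \ref{complemented} with $\delta=1/2$. By the Neumann series $\Phi\Psi$ has an inverse of mb-norm at most $2$, so $U\prec C^*(F_2)\prec A$.

If $A$ is not unital, the unital case gives mb maps $i:U\to\tilde A$ and $p:\tilde A\to U$ with $pi=\id$, where $\tilde A$ is the unitization. Let $\chi$ be the character of $\tilde A$ with kernel $A$. Then $i'=i-\chi i(\cdot)1$ maps $U$ into $A$. Let $P_n$ be the projection of $U$ onto the algebra $U_n\cong U$ of sequences whose first $n$ terms vanish. Then $P_npi'|_{U_n}$ differs from the identity by the rank one map $\chi i(\cdot)P_np(1)$, whose mb-norm tends to $0$. So it is invertible for large $n$, and again $U\prec A$.

Now we use Pe{\l}czy\'nski's method. Write $A\simeq U\oplus Y$ and $U\simeq A\oplus Z$. Since $U\simeq U\oplus U\simeq c_0(U)$, we have
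$$A\simeq U\oplus U\oplus Y\simeq U\oplus A$$
and
$$U\simeq c_0(A)\oplus c_0(Z)\simeq A\oplus c_0(A)\oplus c_0(Z)\simeq A\oplus U.$$
Hence $A\simeq U$. The same applies to $C^*(F_2)$, so $A\simeq C^*(F_2)$. All the maps used have mb-norms bounded independently of $A$.
\end{proof}

\begin{corollary}\label{two} A separable C*-algebra with the LP which is not of type I is completely isomorphic to exactly one of the CAR algebra and $C^*(F_2)$.
\end{corollary}
\begin{proof} The nuclear case is Kirchberg's theorem \cite{KirchbergCAR}, and the non-nuclear case is Theorem \ref{main}. The two algebras are not completely isomorphic, since only the first is exact.
\end{proof}

\begin{corollary} Let $G$ be a countable group. Then $C^*(G)$ has the LP if and only if $G$ is amenable or $C^*(G)\simeq C^*(F_2)$.
\end{corollary}
\begin{proof} The algebra $C^*(G)$ is nuclear if and only if $G$ is amenable.
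\end{proof}

\begin{corollary} For every $\epsilon>0$ the soft torus, that is, the universal C*-algebra generated by unitaries $u,v$ with $\|[u,v]\|\le\epsilon$, is completely isomorphic to $C^*(F_2)$.
\end{corollary}
\begin{proof} It has the LP by \cite{ES}. Any unital C*-algebra generated by two self-adjoint elements $h_1,h_2$ is a quotient of it, via $u\mapsto e^{ith_1}$, $v\mapsto e^{ith_2}$ for small $t>0$. So it is not nuclear.
\end{proof}

\section{A non-nuclear C*-algebra with the LP and no free subquotients}

Our example will be an inductive limit. At each step we impose, on one tuple of elements, a relation which free unitaries violate. We take the direct sum over many random choices of this relation, so that on average imposing it costs very little. The lifting argument follows the treatment of homogeneous relations by Loring and Shulman \cite{LS}. The moment estimate is a simple case of the method of Haagerup and Thorbj{\o}rnsen \cite{HT}.

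Let $\U$ be the universal unital C*-algebra generated by self-adjoint contractions $h_1,\ldots,h_9$. It has the LP, since any unital surjection onto it splits. For $t\in[0,1]$ and a positive contraction $c\in\U$ define unital endomorphisms of $\U$ by
$$\alpha_t(h_i)=th_i,\qquad\pi_c(h_i)=c^{1/2}h_ic^{1/2}.$$
Maps are applied to matrices entrywise. We say that $c$ is {\it $\gamma$-central} if it is a positive contraction and $\|[c,h_i]\|\le\gamma$ for all $i$. Let $\chi_0,\ldots,\chi_N$ be the piecewise linear partition of unity on $[0,1]$ with $\chi_j(k/N)=\delta_{jk}$, and put
\begin{equation}\label{discrete}\pi_{c,N}(a)=\sum_{j=0}^N\chi_j(c)^{1/2}\alpha_{j/N}(a)\chi_j(c)^{1/2}.\end{equation}
We will use that $\|\sum_j\chi_j(c)^{1/2}Y_j\chi_j(c)^{1/2}\|\le\max_j\|Y_j\|$ for any matrices $Y_j$ over $\U^{**}$.

\begin{lemma}\label{cut} Let $\mathcal F\subset\U$ be compact and $\eta>0$. There are $N$ and $\gamma>0$ such that $\|\pi_c(a)-\pi_{c,N}(a)\|\le\eta$ for all $a\in\mathcal F$ and all $\gamma$-central $c$.
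\end{lemma}
\begin{proof} Both maps are contractive, so it suffices to treat finitely many monomials. Let $w$ be a monomial of degree $k$. For fixed $N$, up to errors which tend to $0$ with $\gamma$, we have $\pi_c(w)\approx c^kw$ and $\pi_{c,N}(w)\approx\sum_j(j/N)^k\chi_j(c)w$. Finally $\sum_j(j/N)^k\chi_j(t)\to t^k$ uniformly as $N\to\infty$.
\end{proof}

Let $\mathcal H$ be a finite set of square matrices over $\U$ with $\|\alpha_0(H)\|<1$ for all $H\in\mathcal H$. Let $J(\mathcal H)$ be the smallest ideal of $\U$ modulo which
\begin{equation}\label{relations}\|\alpha_t(H)\|\le1+t\qquad\text{for all }H\in\mathcal H,\ t\in[0,1].\end{equation}
It is a proper ideal, since the character $\alpha_0$ vanishes on it.

\begin{lemma}\label{soft} Let $J=J(\mathcal H)$.

\medskip

(i) For each $0<\mu<1$ there is $\gamma>0$ such that $\pi_c\alpha_\mu(J)\subset J$ for all $\gamma$-central $c$.

\medskip

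(ii) $\U/J$ has the LP.
\end{lemma}
\begin{proof} (i) Let $q:\U\to\U/J$ be the quotient map. The function $m_H(t)=\max_{s\le\mu t}\|q\alpha_s(H)\|$ is continuous and strictly smaller than $1+t$ on $[0,1]$. Choose $\eta>0$ with $m_H(t)+2\eta\le1+t$ for all $t$ and $H$. By Lemma \ref{cut} there are $N$ and $\gamma$ such that
\begin{equation}\label{close}\|\pi_c\alpha_{\mu t}(H)-\pi_{c,N}\alpha_{\mu t}(H)\|\le\eta\end{equation}
for all $t$, $H$ and $\gamma$-central $c$. Also $\|q\pi_{c,N}\alpha_{\mu t}(H)\|\le m_H(t)$. So $q\pi_c\alpha_\mu$ respects (\ref{relations}) and vanishes on $J$.

\medskip

(ii) Let $c=1-e$, where $e$ runs through a quasicentral approximate unit of $J$. For $j\ge1$ we have $\chi_j(0)=0$, so $\chi_j(c)^{1/2}a\to0$ for all $a\in J$. For $j=0$ the matrix $\alpha_0(H)$ is scalar, so $q$ does not change its norm. Hence $\limsup_e\|\pi_{c,N}\alpha_{\mu t}(H)\|\le m_H(t)$ for each $t$. By (\ref{close}) and equicontinuity in $t$, for some $e$ we have $\|\pi_c\alpha_{\mu t}(H)\|\le1+t$ for all $t$ and $H$. So $\pi_c\alpha_\mu$ induces a $\ast$-homomorphism $\U/J\to\U$. Its composition with $q$ sends $q(h_i)$ to $\mu q(h_i)$. Letting $\mu\to1$, we see that the identity of $\U/J$ factors approximately through $\U$.
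\end{proof}

Fix $R=10^4$. We call a tuple $V=(V_1,\ldots,V_R)$ of $n\times n$ matrices {\it admissible} if $\|V_j\|\le4$ and $\tr(V_j^*V_j)=1$ for all $j$. For a tuple $a=(a_1,\ldots,a_R)$ in $\U$ put
$$H_{V,a}=\frac1{8\sqrt R}\sum_{j=1}^RV_j\otimes a_j.$$
If $V$ is admissible and each $a_j$ is moved by at most $1/400$, then $H_{V,a}$ moves by at most $1/8$. We write $\avg$ for the average over a finite set.

\begin{lemma}\label{random} Let $a$ be an $R$-tuple of contractions in $\U$ and let $\gamma>0$. There are a finite non-empty set $L$ of admissible tuples and $\gamma$-central elements $c_V$, $V\in L$, such that $\|\avg_V(1-c_V)\|\le\gamma$ and
$$\|\alpha_0(H_{V,a})\|\le1/2,\qquad\|\pi_{c_V}\alpha_t(H_{V,a})\|\le1\qquad(V\in L,\ t\in[0,1]).$$
\end{lemma}
\begin{proof} After decreasing $\gamma$, we can assume that $\gamma$ and some $N$ satisfy Lemma \ref{cut} for the compact set $\{\alpha_t(a_j):t\in[0,1],\ j\le R\}$ and $\eta=1/400$. Choose a finite set $\mathcal T\subset[0,1]$ such that every tuple $\alpha_{t'}(a)$ is within $1/400$ of $\alpha_t(a)$ for some $t\in\mathcal T$.

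\medskip

{\it Claim:} There is $\beta>0$ with the following property. For any finite family of positive $b_V\in\U$ with $\|\avg_Vb_V\|\le\beta$ there are $\gamma$-central $c_V$ with $\|\avg_V(1-c_V)\|\le\gamma$, whose support projections $P_V\in\U^{**}$ satisfy $P_Vb_VP_V\le1/2$.

\medskip

{\it Proof of Claim:} Let $\U'$ be the universal unital C*-algebra generated by $\U$ and a positive contraction $b$, and let $I$ be the ideal generated by $b$. Put $g=(1-2b)_+$, so that $1-g\in I$. Let $c=g(1-e)g$, where $e$ belongs to a quasicentral approximate unit of $I$. Then $1-c\in I$. Since $c-(1-e)\to0$, we can fix $e$ such that $\|[c,h_i]\|\le\gamma$ for all $i$.

Let $\phi_V:\U'\to\U$ be the $\ast$-homomorphism which fixes $\U$ and sends $b$ to $\min(b_V,1)$. Put $c_V=\phi_V(c)$. Its support lies under the spectral projection of $b_V$ for $[0,1/2]$. The ucp map $\Xi=\avg_V\phi_V$ fixes $\U$, and $0\le\Xi(b^2)\le\Xi(b)\le\beta$. So for small $\beta$, Lemma \ref{continuity} gives $\|\Xi(1-c)\|\le\gamma$. This proves the claim.

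\medskip

Let $V_1,\ldots,V_R$ be random $n\times n$ matrices whose entries are independent and equal to $\pm n^{-1/2}$ with equal probability. Put $S_t=\sum_jV_j\otimes\alpha_t(a_j)$ and $p=\lfloor\sqrt n\rfloor$. The element $\mathbb E(\Tr\otimes\id)((S_t^*S_t)^p)$ is a linear combination of contractions with coefficients $\mathbb E\Tr(V_{j_1}^*V_{j_2}\cdots V_{j_{2p}})$. These coefficients are non-negative, and they do not decrease if the signs are replaced by standard real Gaussian variables. Let $G$ be an $n\times n$ matrix with independent $N(0,1/n)$ entries. Then $\mathbb P(\|G\|\ge2+s)\le e^{-ns^2/2}$ for $s>0$ \cite[Theorem II.13]{DS}. Hence for large $n$ and all $t$
\begin{equation}\label{moments}\|\mathbb E(\Tr\otimes\id)((S_t^*S_t)^p)\|\le R^p\,\mathbb E\Tr((G^*G)^p)\le n(9R)^p.\end{equation}
In the same way $\mathbb E\Tr((V_j^*V_j)^p)\le n9^p$. Let $L$ be the set of outcomes for which $\|V_j\|\le4$ for all $j$ and the scalar matrix $S_0$ has norm at most $4\sqrt R$. By Markov's inequality $L$ has probability at least $1/2$ for large $n$. Each $V\in L$ is admissible and satisfies $\|\alpha_0(H_{V,a})\|\le1/2$. Put
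$$b_V=n\sum_{t\in\mathcal T}(\Tr\otimes\id)\Big(\Big(\frac{S_t^*S_t}{16R}\Big)^p\Big).$$
By (\ref{moments}), $\|\avg_{V\in L}b_V\|\le2|\mathcal T|n^2(9/16)^p$. We fix $n$ so large that this is at most $\beta$, and take $c_V$ and $P_V$ from the claim.

Every positive $X\in M_n\otimes\U$ satisfies $X\le n\,1\otimes(\Tr\otimes\id)(X)$ and $X\le1+X^p$. So for $t\in\mathcal T$ we have $S_t^*S_t\le16R\,(1\otimes(1+b_V))$, and therefore $\|S_t(1\otimes P_V)\|\le5\sqrt R$. By the choice of $\mathcal T$,
$$\|\alpha_t(H_{V,a})(1\otimes P_V)\|\le\frac58+\frac18=\frac34\qquad\text{for all }t\in[0,1].$$
For $j\ge1$ we have $\chi_j(c_V)^{1/2}=P_V\chi_j(c_V)^{1/2}$. So (\ref{discrete}) gives $\|\pi_{c_V,N}\alpha_t(H_{V,a})\|\le3/4$. By the choice of $N$ and $\gamma$, $\|\pi_{c_V}\alpha_t(H_{V,a})\|\le7/8$.
\end{proof}

\begin{theorem}\label{example} There is a separable unital non-nuclear C*-algebra $A$ with the LP such that $C^*(F_2)$ is not a quotient of any C*-subalgebra of $A$.
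\end{theorem}
\begin{proof} Let $a^{(1)},a^{(2)},\ldots$ be dense in the set of $R$-tuples of contractions in $\U$. We construct finite sets $L_k$ of admissible tuples and endomorphisms $\pi_V$ of $\U$, $V\in L_k$. For $s=(V^1,\ldots,V^k)\in\Sigma_k:=L_1\times\cdots\times L_k$ we write
$$J_s=J(\{H_{V^1,a^{(1)}},\ldots,H_{V^k,a^{(k)}}\}).$$
The set $\Sigma_0$ consists of the empty sequence, and its ideal is $0$.

Given $L_1,\ldots,L_{k-1}$, choose $\mu<1$ and then $\gamma>0$ such that $1-\mu+2\sqrt\gamma\le8^{-k}$ and Lemma \ref{soft}(i) holds for every $J_s$, $s\in\Sigma_{k-1}$. Let $L_k$ and $c_V$ be given by Lemma \ref{random} for $a^{(k)}$ and $\gamma$, and put $\pi_V=\pi_{c_V}\alpha_\mu$. Then $\pi_V$ maps $J_s$ into itself and vanishes on $J(\{H_{V,a^{(k)}}\})$. So it induces a $\ast$-homomorphism
$$\pi_V:\U/J_{(s,V)}\to\U/J_s,\qquad s\in\Sigma_{k-1},\ V\in L_k.$$
We have $c^{1/2}hc^{1/2}-h=(c^{1/2}-1)h+c^{1/2}h(c^{1/2}-1)$ and $(1-c^{1/2})^2\le1-c$. Hence
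$$\|\avg_V|\pi_V(h_i)-h_i|^2\|^{1/2}\le1-\mu+2\sqrt\gamma\le8^{-k}.$$
Using $\pi_V(wh_i)-wh_i=\pi_V(w)(\pi_V(h_i)-h_i)+(\pi_V(w)-w)h_i$ and induction, we obtain for every monomial $w$ of degree $l$
\begin{equation}\label{cheap}\|\avg_V\pi_V(w)-w\|\le\|\avg_V|\pi_V(w)-w|^2\|^{1/2}\le l8^{-k}.\end{equation}

Let $A_k=\bigoplus_{s\in\Sigma_k}\U/J_s$, so that $A_0=\U$. The quotient maps $\U/J_s\to\U/J_{(s,V)}$ define unital $\ast$-homomorphisms $A_{k-1}\to A_k$. Let $A=\varinjlim A_k$, with connecting maps $\iota_{j,k}:A_j\to A_k$ and $\iota_{j,\infty}:A_j\to A$.

\medskip

{\it $A$ has the LP.} Define ucp maps $r_k:A_k\to A_{k-1}$ by $r_k(b)_s=\avg_{V\in L_k}\pi_V(b_{(s,V)})$. Suppose $b\in A_j$ has polynomial components. By (\ref{cheap}) there is $C_b$ such that
$$\|r_k\iota_{j,k}(b)-\iota_{j,k-1}(b)\|\le C_b8^{-k},\qquad k>j.$$
So for each $k$ the limit $\sigma_k(\iota_{j,\infty}(b))=\lim_mr_{k+1}\cdots r_m\iota_{j,m}(b)$ exists, and it defines a ucp map $\sigma_k:A\to A_k$. The same estimate shows that $\iota_{k,\infty}\sigma_k\to\id_A$ point-norm. Each $A_k$ has the LP by Lemma \ref{soft}(ii). Hence $A$ has the LP.

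\medskip

{\it $A$ is not nuclear.} Let $G$ be the free product of nine copies of $\mathbb Z/2$, with generators $g_i$ and left regular representation $\lambda$. Put $X=\sum_i\iota_{0,\infty}(h_i)\otimes\lambda(g_i)\in A\odot C^*_r(G)$. We have $\lambda(g_i)=v_i+v_i^*$, where the $v_i$ are partial isometries with orthogonal ranges. So $\|X\|_{\min}\le6$.

On the other hand, $\sum_ih_i\otimes\lambda(g_i)$ has norm $9$ in $\U\otimes_{\max}C^*_r(G)$, as one sees by sending $h_i$ to right translation by $g_i$. By (\ref{cheap}), $\|\sigma_0\iota_{0,\infty}(h_i)-h_i\|\le\sum_{k\ge1}8^{-k}=1/7$. Applying $\sigma_0\otimes\id$ we get $\|X\|_{\max}\ge9-9/7>6$.

\medskip

{\it $C^*(F_2)$ is not a subquotient.} Suppose a C*-subalgebra $B\subset A$ surjects onto $C^*(F_2)$. Let $u_1,\ldots,u_R$ be the generators of a copy of $C^*(F_R)$ in $C^*(F_2)$, and lift them to contractions $b_j\in B$. The algebra $C^*(F_2)$ has a faithful irreducible representation \cite{Choi}. Viewed as a representation of $B$, it is contained in the restriction of an irreducible representation $\pi$ of $A$. For admissible $V$ the contractions $\overline{V_j}/4$ are simultaneous compressions of unitaries. Hence
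\begin{equation}\label{lower}\Big\|\sum_jV_j\otimes\pi(b_j)\Big\|\ge\Big\|\sum_jV_j\otimes u_j\Big\|\ge\frac14\Big\|\sum_jV_j\otimes\overline{V_j}\Big\|\ge\frac R4=2500.\end{equation}

The units of the summands of each $A_k$ have central images in $A$. Since $\pi$ is irreducible, there are $V^k\in L_k$ such that, for every $k$, the representation $\pi\iota_{k,\infty}$ factors through the single summand $\U/J_{(V^1,\ldots,V^k)}$. So $\pi_0=\pi\iota_{0,\infty}$ maps $\U$ onto $\pi(A)$, and $\|\pi_0(H_{V^k,a^{(k)}})\|\le2$ for all $k$ by (\ref{relations}). Choose $k$ with $\|\pi_0(a_j^{(k)})-\pi(b_j)\|\le1/400$ for all $j$. Then
$$\Big\|\sum_jV^k_j\otimes\pi(b_j)\Big\|\le8\sqrt R\,\Big(2+\frac18\Big)=1700,$$
which contradicts (\ref{lower}).
\end{proof}

\begin{remark} By Theorem \ref{main} the algebra $A$ of Theorem \ref{example} is completely isomorphic to $C^*(F_2)$. However there are no ucp maps $\Psi:C^*(F_2)\to A$ and $\Phi:A\to C^*(F_2)$ with $\Phi\Psi=\id$, because $\Phi$ would restrict to a surjective $\ast$-homomorphism on $C^*(\Psi(x_1),\Psi(x_2))$. So $\delta=0$ is impossible both in Corollary \ref{complemented} and in Theorem \ref{factorization}.
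\end{remark}

\begin{thebibliography}{99}

\bibitem{AC} L. Accardi and C. Cecchini, Conditional expectations in von Neumann algebras and a theorem of Takesaki, J. Funct. Anal. 45 (1982), 245--273.

\bibitem{Arveson} W. Arveson, Notes on extensions of C*-algebras, Duke Math. J. 44 (1977), 329--355.

\bibitem{BK} H. Barnum and E. Knill, Reversing quantum dynamics with near-optimal quantum and classical fidelity, J. Math. Phys. 43 (2002), 2097--2106.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, Kazhdan's property (T), Cambridge University Press, 2008.

\bibitem{CDI} I. Chifan, D. Drimbe and A. Ioana, Embedding universality for II$_1$ factors with property (T), Adv. Math. 417 (2023); arXiv:2205.07442.

\bibitem{Choi} M.-D. Choi, The full C*-algebra of the free group on two generators, Pacific J. Math. 87 (1980), 41--48.

\bibitem{ChoiEffros} M.-D. Choi and E. Effros, The completely positive lifting problem for C*-algebras, Ann. of Math. 104 (1976), 585--609.

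\bibitem{ConnesJones} A. Connes and V. Jones, Property T for von Neumann algebras, Bull. London Math. Soc. 17 (1985), 57--62.

\bibitem{DS} K. Davidson and S. Szarek, Local operator theory, random matrices and Banach spaces, in: Handbook of the geometry of Banach spaces, Vol. I, North-Holland, 2001, 317--366.

\bibitem{DongTao} Z. Dong and J. Tao, A separable C*-algebra with the local lifting property but without the lifting property, arXiv:2612.20821.

\bibitem{ES} D. Enders and T. Shulman, On the (Local) Lifting Property, arXiv:2403.12224.

\bibitem{HJX} U. Haagerup, M. Junge and Q. Xu, A reduction method for noncommutative $L_p$-spaces and applications, Trans. Amer. Math. Soc. 362 (2010), 2125--2165.

\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen, Random matrices and K-theory for exact C*-algebras, Doc. Math. 4 (1999), 341--450.

\bibitem{Ioana} A. Ioana, Failure of the local lifting property for $C^*(\mathbb F_2\times\mathbb F_2)$, arXiv:2611.36797.

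\bibitem{Kirchberg} E. Kirchberg, On non-semisplit extensions, tensor products and exactness of group C*-algebras, Invent. Math. 112 (1993), 449--489.

\bibitem{KirchbergUHF} E. Kirchberg, Commutants of unitaries in UHF algebras and functorial properties of exactness, J. Reine Angew. Math. 452 (1994), 39--77.

\bibitem{KirchbergCAR} E. Kirchberg, On subalgebras of the CAR-algebra, J. Funct. Anal. 129 (1995), 35--63.

\bibitem{KMP} A. Kitaev, D. Mayers and J. Preskill, Superselection rules and quantum protocols, Phys. Rev. A 69 (2004), 052326.

\bibitem{LS} T. Loring and T. Shulman, Noncommutative semialgebraic sets and associated lifting problems, Trans. Amer. Math. Soc. 364 (2012), 721--744.

\bibitem{Ma} Y. Ma, Failure of the local lifting property for the product of two free groups, arXiv:2612.03988.

\bibitem{Milutin} A. A. Milutin, Isomorphism of the spaces of continuous functions over compact sets of the cardinality of the continuum (Russian), Teor. Funkci\u\i\ Funkcional. Anal. i Prilo\v zen. 2 (1966), 150--156.

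\bibitem{Ozawa} N. Ozawa, About the QWEP conjecture, Internat. J. Math. 15 (2004), 501--530.

\bibitem{Pelczynski} A. Pe{\l}czy\'nski, Projections in certain Banach spaces, Studia Math. 19 (1960), 209--228.

\bibitem{PisierLP} G. Pisier, On the lifting property for C*-algebras, J. Noncommut. Geom. 16 (2022); arXiv:2009.12911.

\bibitem{PR} G. Pisier and J. Roydor, Operator space theory from the maximal viewpoint, arXiv:2610.21929.

\bibitem{Popa} S. Popa, Free-independent sequences in type II$_1$ factors and related problems, Ast\'erisque 232 (1995), 187--202.

\bibitem{RoydorProduct} J. Roydor, $C^*(\mathbb F_2\times\mathbb F_2)$ fails the local lifting property, arXiv:2611.31147.

\bibitem{Roydor} J. Roydor, Von Neumann--Day type theorems for C*-algebras with the local lifting property, arXiv:2612.47166.

\bibitem{Takesaki} M. Takesaki, Theory of operator algebras II, Springer, 2003.

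\bibitem{Ueda} Y. Ueda, Amalgamated free product over Cartan subalgebra, Pacific J. Math. 191 (1999), 359--392.

\end{thebibliography}

\end{document}
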